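\documentclass[11pt, letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\db}{\bar\partial_b}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\dVol}{dVol}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title[The second Chern form and extension of bundles]{The second Chern form and the extension of holomorphic bundles over normal varieties}
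\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove two necessary and sufficient conditions for a holomorphic vector bundle to extend as a coherent sheaf. Both involve only the second Chern character. First, let $E$ be a CR bundle on the boundary of a strictly pseudoconvex domain in a normal Stein surface. We show that $E$ bounds a coherent sheaf, or equivalently a Hermitian-Yang-Mills connection on a resolution, if and only if the Chern-Simons functional is bounded below on the metrics of $E\oplus\OO$. Second, a bundle defined outside an analytic set of codimension two in a normal complex space extends if and only if it locally has a metric whose second Chern character form has an integrable lower bound. As applications, we obtain coherence of limits in degenerations whose interiors are not controlled, and a criterion for a bundle near an ample curve to be algebraic.
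\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The Donaldson-Uhlenbeck-Yau (DUY) theorem produces Hermitian-Yang-Mills (HYM) connections from stable bundles \cite{Don85,UY,Don87}. To go back from gauge theory to algebraic geometry one needs an extension theorem. A limit of connections gives a holomorphic bundle on only part of the variety, and this bundle has to be shown to come from a coherent sheaf. Across analytic sets of codimension at least three there is no obstruction, by a theorem of Siu \cite{Siu69}. In codimension two there is one, already for line bundles on $\C^2\setminus\{0\}$ \cite{Serre}.

The classical criteria in codimension two restrict the whole curvature tensor. One kind asks for positivity \cite{Shiffman,Siu72,DI}. The other asks for an $L^2$ bound, as in the theorems of Uhlenbeck \cite{Uhl}, Bando-Siu \cite{BS} and Shevchishin \cite{Shev} on smooth manifolds. The question arises again in the work of Chen-Wentworth \cite{CW} on the DUY theorem for normal varieties. They extend their limiting bundles either by assuming that the variety is smooth in codimension two, or by using the global sections available in a projective family. Smoothness in codimension two is also assumed in \cite{Chen} for the passage from connections to sheaves.

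In this paper we show that extension is governed by a single scalar form. For a Hermitian holomorphic bundle $(E,h)$ with Chern curvature $F_h$, let
$$
\kappa(h)=-\ch_2(E,h)=\frac1{8\pi^2}\Tr(F_h\wedge F_h)\ .
$$
If $\Lambda F_h=0$ on a surface, then $8\pi^2\kappa(h)=|F_h|^2\dVol$. This identity is the source of the Bogomolov-Gieseker inequality. In general $\kappa(h)$ has no sign, and it does not bound $F_h$.

\subsection{Main results}

\subsubsection{A DUY theorem for boundary values}
Let $X$ be a normal Stein surface, and let $\Omega\Subset X$ be a domain whose boundary $M\subset X^{reg}$ is smooth, connected and strictly pseudoconvex. Fix a resolution $\widehat\Omega\to\Omega$ and a K\"ahler metric on $\widehat\Omega\cup M$. A \emph{CR bundle} is a smooth complex vector bundle $E\to M$ with an operator $\db:\Gamma(E)\to\Gamma(\Lambda^{0,1}\otimes E)$ satisfying the Leibniz rule. We say that $E$ \emph{bounds} a coherent sheaf on $\Omega$ or $\widehat\Omega$ if near $M$ the sheaf is a holomorphic bundle, smooth up to $M$, which induces $E$.

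A Hermitian metric $h$ on a CR bundle determines a connection $A_h$, due to Tanaka. We write $\CS(h)\in\mathbb R$ for its Chern-Simons invariant relative to a fixed connection (see Section \ref{sec:tanaka}). This is a function on the space of metrics, well defined up to an additive constant.

\begin{thm}[{\sc Boundary DUY}]\label{thm:A}
For a CR bundle $E\to M$, the following are equivalent:
\begin{itemize}
\item[(I)] $E$ bounds a reflexive coherent sheaf on $\Omega$;
\item[(II)] $E$ bounds a holomorphic bundle on $\widehat\Omega$, to which every metric on $E$ extends as a solution of $\Lambda F=0$;
\item[(III)] $\CS$ is bounded below on the space of metrics of $E\oplus\OO$;
\item[(IV)] the operator $\db$ of $E$ has closed range in $L^2$.
\end{itemize}
\end{thm}

The implications (I)$\Rightarrow$(II)$\Rightarrow$(III) come from Donaldson's solution of the Dirichlet problem \cite{Don92}. Condition (III) is the form that the Bogomolov-Gieseker inequality takes on a manifold with boundary. The new content is the converse: this inequality, which refers only to $M$, forces a holomorphic filling to exist. The step (IV)$\Rightarrow$(I) adapts the embedding theorem of Boutet de Monvel and Kohn \cite{BdM,Kohn}.

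\begin{rmk}
The closest earlier results known to us concern the embedding of CR three-manifolds. The CR Paneitz operator is nonnegative on an embeddable one \cite{Tak20}, and a converse was proved in \cite{CCY} when the Webster curvature is positive. On the non-embeddable Rossi sphere the operator has infinitely many negative eigenvalues \cite{Tak24}. The functional $\CS$ is a nonlinear analogue of the Paneitz quadratic form, and Theorem \ref{thm:A} requires no curvature assumption.
\end{rmk}

\subsubsection{Removable singularities}
Now let $X$ be a normal complex space of dimension $n\geq2$, and let $S\supset X\setminus X^{reg}$ be an analytic subset of codimension at least two. Let $\omega$ be a Hermitian form on $X$, locally induced by an embedding. On $X\setminus S$, define $\kappa^+(h)$ at each point to be the least $c\geq0$ such that $\kappa(h)\leq c\,\omega^2$ on every complex $2$-plane in the tangent space. If $n=2$, then $\kappa^+(h)\omega^2$ is the positive part of $\kappa(h)$, and $\omega$ plays no role.

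\begin{thm}[{\sc Extension criterion}]\label{thm:B}
A holomorphic vector bundle $E\to X\setminus S$ extends to a reflexive coherent sheaf on $X$ if and only if every point of $S$ has a neighborhood $V$ such that $E|_{V\setminus S}$ has a smooth Hermitian metric $h$ with
\begin{equation}\label{eqn:mass}
\int_{V\setminus S}\kappa^+(h)\,\omega^n<\infty\ .
\end{equation}
\end{thm}

Thus on a punctured surface, a bundle which does not extend has infinite positive instanton charge for every metric. The metric $h$ need not satisfy any equation, and nothing is assumed about the negative part of $\kappa(h)$ or about the size of $F_h$. To our knowledge the theorem is new even for the punctured ball in $\C^2$. It has consequences of both classical kinds.

\begin{cor}\label{cor:B}
A Hermitian holomorphic bundle $(E,h)$ on $X\setminus S$ extends to a reflexive coherent sheaf in each of the following cases:
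\begin{enumerate}
\item $\ch_2(E,h)$ is nonnegative on complex $2$-planes;
\item $F_h$ is square integrable for some Hermitian metric $g$ on $X\setminus S$, where $g$ is arbitrary if $n=2$, and $g\geq\omega$ if $n>2$.
\end{enumerate}
\end{cor}

There is no energy bound in (1). In (2) no condition is placed on the curvature or the Sobolev constant of $g$, which may be complete or collapsed near $S$.

\subsubsection{Degeneration and restriction}
We return to the setting of Theorem \ref{thm:A}. A lower bound for $\CS$ is preserved under limits. This gives a counterpart for bundles of Bishop's compactness theorem for analytic sets.

\begin{cor}[{\sc Coherence of limits}]\label{cor:limit}
Let $(\E_j,H_j)$ be Hermitian holomorphic bundles over compact K\"ahler surfaces $Z_j$ with strictly pseudoconvex boundary. Suppose $\partial Z_j$ and $\E_j|_{\partial Z_j}$ are smoothly identified with $M$ and $E$, in such a way that:
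\begin{itemize}
\item the CR structures of $\partial Z_j$ converge smoothly to that of $M$;
\item the restrictions to $M$ of $H_j$ and its Chern connection converge smoothly to a metric on $E$ and a connection inducing $\db$.
\end{itemize}
If $\sup_j\int_{Z_j}\kappa(H_j)<\infty$, then $E$ bounds a reflexive sheaf on $\Omega$.
\end{cor}

In contrast with the extension of limits in \cite{CW}, the $Z_j$ need not form a family, the $H_j$ need not be HYM, and nothing is required to converge in the interior. The last application decides which bundles near an ample curve are restrictions from the ambient surface.

\begin{cor}[{\sc Algebraicity near an ample curve}]\label{cor:alg}
Suppose $X=Y\setminus C$, where $Y$ is a normal projective surface and $C$ is an ample divisor. Let $\F$ be a holomorphic bundle on a neighborhood of $Y\setminus\Omega$. Then $\F$ agrees near $Y\setminus\Omega$ with an algebraic reflexive sheaf on $Y$ if and only if $\CS$ is bounded below on the metrics of $\F|_M\oplus\OO$.
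\end{cor}

\subsection{Sketch of the proofs}
For Theorem \ref{thm:A}, we regard $E\oplus\OO$ as an extension with an exact second fundamental form $\beta=\db\sigma$. The Chern-Simons invariant is then a quadratic form in $\beta$ plus $\int|\beta|^4$, and $4$ is the critical Sobolev exponent of $M$. If the range of $\db$ is not closed, there are exact forms of arbitrarily high frequency on which the quadratic form is negative. By criticality, each of them lowers $\CS$ by a definite amount. Forms of very different frequencies hardly interact, so these amounts add up.

For Theorem \ref{thm:B}, we fibre a surface germ by curves $C_s$ and push the bundle forward from $C_s$ to $\PP^1$. For most $s$ the result is trivial, and we must show that the trivialization is meromorphic at $s=0$. We construct a renormalized Donaldson functional $\M(s)$. Its Laplacian is the fibre integral of $\kappa(h)$ up to a bounded term, and it dominates the logarithmic size of the trivialization up to $O(\log1/|s|)$. An upper bound on $\kappa(h)$ therefore yields a nonnegative superharmonic majorant, and this forces polynomial growth.

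Throughout, $C$ in an estimate denotes a constant that may change from line to line.

\section{Boundary DUY theorem}

\subsection{The Chern-Simons functional}\label{sec:tanaka}
Let $\rho$ be a defining function of $\Omega$ and let $\theta=i\bar\partial\rho|_M$. Then $dv=\theta\wedge d\theta$ is positive for the boundary orientation. Locally write $d\theta=i\zeta\wedge\bar\zeta$, and let $T,Z,\bar Z$ be the frame dual to $\theta,\zeta,\bar\zeta$, with $Z$ of type $(1,0)$. We give $\bar\zeta$ unit length, and $\|\cdot\|$ denotes the $L^2$ norm.

For connections $A$ and $A+a$ on a bundle over $M$, set
$$
\CS(A+a,A)=\frac1{8\pi^2}\int_M\Tr\Bigl(2a\wedge F_A+a\wedge d_Aa+\frac23a\wedge a\wedge a\Bigr)\ .
$$
Recall that $\CS(A_2,A_0)=\CS(A_2,A_1)+\CS(A_1,A_0)$, and that $\CS(g^*A,A)=0$ for any complex gauge transformation $g$ homotopic to the identity. Hence $\CS(A_1,A_0)$ is real whenever each $A_i$ preserves some metric. If the $A_i$ are the restrictions of the Chern connections of metrics $H_i$ on a bundle over a compact surface bounded by $M$, then
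\begin{equation}\label{eqn:stokes}
\CS(A_1,A_0)=\int\bigl(\kappa(H_1)-\kappa(H_0)\bigr)\ .
\end{equation}

Call a connection $A$ on a Hermitian CR bundle $(E,h)$ \emph{compatible} if it preserves $h$ and induces $\db$. Its curvature is then $R_A\,\zeta\wedge\bar\zeta$ modulo $\theta$, where $R_A$ is a Hermitian endomorphism. The connection in the next lemma is Tanaka's \cite{Tanaka}.

\begin{lem}\label{lem:tanaka}
There is a unique compatible connection $A_h$ with $R_{A_h}=0$. For any compatible $A$,
$$
\CS(A_h,A)=\frac1{8\pi^2}\int_M\Tr(R_A^2)\,dv\geq0\ .
$$
\end{lem}

\begin{proof}
The compatible connections are $A+iu\theta$ with $u$ Hermitian, and $R_{A+iu\theta}=R_A-u$. So $A_h=A+iR_A\theta$. Finally,
$8\pi^2\CS(A+iu\theta,A)=\int_M\Tr(2uR_A-u^2)\,dv$.
\end{proof}

We define $\CS(h)=\CS(A_h,A_0)$, where $A_0$ is any fixed unitary connection.

\subsection{Bogomolov-Gieseker inequality with boundary}
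We use the following result.

\begin{thm}[{Donaldson \cite[Thm.\ 1]{Don92}}]\label{thm:don}
Let $\E$ be a holomorphic bundle over a compact connected K\"ahler manifold with nonempty boundary. Every metric on $\E$ over the boundary extends uniquely to a metric which is smooth up to the boundary and satisfies $\Lambda F=0$.
\end{thm}

\begin{cor}\label{cor:BG}
Let $(\E,H)$ be a Hermitian holomorphic bundle over a compact K\"ahler surface with strictly pseudoconvex boundary. Let $A$ be the restriction of its Chern connection to the boundary. Then every metric $h$ over the boundary satisfies
$$
\CS(A_h,A)\geq-\int\kappa(H)\ .
$$
\end{cor}

\begin{proof}
Extend $h$ to $H'$ by Theorem \ref{thm:don}, so that $\kappa(H')\geq0$. The Chern connection of $H'$ restricts to a connection $A'$ compatible with $h$. By Lemma \ref{lem:tanaka}, $\CS(A_h,A)\geq\CS(A',A)$. Now apply \eqref{eqn:stokes}.
\end{proof}

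\subsection{Exact extensions}
Fix a metric $h$ on $E$ and let $A=A_h$. For a smooth section $\sigma$ of $E$, let $h_\sigma$ be the pullback of the metric $h\oplus1$ on $E\oplus\OO$ by
$g_\sigma=\left(\begin{smallmatrix}1&\sigma\\0&1\end{smallmatrix}\right)$.
We regard a section of $\Lambda^{0,1}\otimes E$ as an $E$-valued one-form $\beta=b\,\bar\zeta$, and put
$$
Q(\beta)=\|\db^*\beta\|^2-\int_M\beta^*\wedge d_A\beta\ ,\qquad
I(\beta)=Q(\beta)+\int_M|\beta|^4\,dv\ .
$$

\begin{lem}\label{lem:quartic}
$4\pi^2\bigl(\CS(h_\sigma)-\CS(h\oplus1)\bigr)=I(\db\sigma)$.
\end{lem}

\begin{proof}
Let $\beta=\db\sigma=b\,\bar\zeta$. The map $g_\sigma$ is homotopic to the identity, and it carries the pair $(\db,h_\sigma)$ to
$\bigl(\left(\begin{smallmatrix}\db&-\beta\\0&\db\end{smallmatrix}\right),h\oplus1\bigr)$.
A connection compatible with the second pair is
$$
B=(A\oplus d)+a\ ,\qquad a=\begin{pmatrix}0&-\beta\\ \beta^*&0\end{pmatrix}\ .
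$$
Terms of odd degree in $a$ are traceless. Integrating by parts once, we find
$$
8\pi^2\CS(B,A\oplus d)=\int_M\Tr(a\wedge d_{A\oplus d}\,a)=-2\int_M\beta^*\wedge d_A\beta\ .
$$
Stokes' theorem for $\theta\wedge\tau^*\beta$, with $\tau\in\Gamma(E)$ arbitrary, shows that $d_A\beta=-(\db^*\beta)\,\zeta\wedge\bar\zeta$ modulo $\theta$. Therefore
$$
R_B=\begin{pmatrix}bb^*&\db^*\beta\\(\db^*\beta)^*&-|b|^2\end{pmatrix}\ ,\qquad
\Tr(R_B^2)=2|\beta|^4+2|\db^*\beta|^2\ .
$$
The formula now follows from Lemma \ref{lem:tanaka}.
\end{proof}

Couple $A$ with any unitary connection on $\Lambda^{0,1}$, and set
$$
\|\beta\|_S^2=\|\nabla_Z\beta\|^2+\|\nabla_{\bar Z}\beta\|^2+\|\beta\|^2\ .
$$
The Folland-Stein embedding theorem (see \cite{FS} and \cite[Sec.\ 5]{JL}) states that bounded sets for this norm are precompact in $L^2$, and that
\begin{equation}\label{eqn:sobolev}
\int_M|\beta|^4\,dv\leq C_0\|\beta\|_S^4\ .
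\end{equation}

\begin{lem}\label{lem:garding}
$Q(\beta)\leq-\frac12\|\beta\|_S^2+C\bigl(\|\db^*\beta\|^2+\|\beta\|^2\bigr)$ for all smooth $\beta$.
\end{lem}

\begin{proof}
Since $\zeta\wedge\theta\wedge\bar\zeta=i\,dv$, we have
$\beta^*\wedge d_A\beta=\bigl(\langle i\nabla_T\beta,\beta\rangle+O(|\beta|^2)\bigr)dv$.
Moreover $[Z,\bar Z]=-iT$ modulo $Z$ and $\bar Z$. Integration by parts then gives
$$
\int_M\beta^*\wedge d_A\beta=\|\nabla_{\bar Z}\beta\|^2-\|\nabla_Z\beta\|^2+O(\|\beta\|\,\|\beta\|_S)\ .
$$
Since $\|\nabla_Z\beta\|\leq\|\db^*\beta\|+C\|\beta\|$, the lemma follows.
\end{proof}

We come to the main step. By Friedrichs' lemma, the minimal and maximal closed extensions of $\db$ in $L^2$ coincide, so condition (IV) is unambiguous.

\begin{prop}\label{prop:unbounded}
If the range of $\db$ is not closed, then $\inf_\sigma\CS(h_\sigma)=-\infty$.
\end{prop}

\begin{proof}
By assumption, $0$ is an accumulation point of the spectrum of $\Box=\db^*\db$. A nonzero $\sigma$ in the spectral subspace of $(0,1/j]$ satisfies $0<\|\Box\sigma\|^2\leq\|\db\sigma\|^2/j$. All powers of a symmetric first order differential operator on a closed manifold are essentially self-adjoint \cite{Chernoff}. Applied to $\db+\db^*$, this shows that smooth sections are dense for the graph norm of $\Box$. So there are \emph{smooth} sections $\sigma_j$ such that $\alpha_j=\db\sigma_j$ satisfies
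$$
\|\alpha_j\|=1\ ,\qquad\|\db^*\alpha_j\|\longrightarrow0\ .
$$
Any weak limit of a subsequence of the $\alpha_j$ lies in $\ker\db^*$ and in the closure of the range of $\db$, so it is zero. Thus no subsequence converges in $L^2$, and by precompactness $\|\alpha_j\|_S\to\infty$. Let $\beta_j=\alpha_j/\|\alpha_j\|_S$. Lemma \ref{lem:garding} and \eqref{eqn:sobolev} give
$$
\limsup_jQ(\beta_j)\leq-\frac12\ ,\qquad\int_M|\beta_j|^4\,dv\leq C_0\ .
$$
Also $\beta_j\to0$ in $L^2$, and hence in $L^3$ by interpolation.

Now fix any smooth $\beta$ and any $t\in\mathbb R$. The mixed term of $Q(\beta+t\beta_j)$ tends to zero, because all derivatives can be moved onto $\beta$. The mixed terms of $|\beta+t\beta_j|^4$ are bounded by $C(|\beta_j|+|\beta_j|^3)$. Taking $t^2=1/(4C_0)$, we obtain
$$
\limsup_jI(\beta+t\beta_j)\leq I(\beta)-\frac{t^2}2+C_0t^4=I(\beta)-\frac1{16C_0}\ .
$$
The last constant does not depend on $\beta$. If $\beta$ lies in $\db\Gamma(E)$, then so does $\beta+t\beta_j$. Hence $I$ has no finite infimum on $\db\Gamma(E)$, and Lemma \ref{lem:quartic} completes the proof.
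\end{proof}

\subsection{Existence of CR sections}
For the trivial bundle, the results of this subsection are due to Kohn \cite{Kohn} and Boutet de Monvel \cite{BdM}. We include the proofs with coefficients.

\begin{lem}\label{lem:kohn}
Suppose $\db$ has closed range, and let $m\geq0$ be an integer. If $v\in L^2$ is orthogonal to $\ker\db$ and $w=\db v\in H^m$, then $\|v\|_{H^m}\leq C_m\|w\|_{H^m}$.
\end{lem}

\begin{proof}
By the closed graph theorem it is enough to show that $v\in H^m$. The range of $\db^*$ is also closed, so $v=\db^*\alpha$ with $\alpha\in L^2$.

The characteristic set of $\db$ consists of the nonzero multiples of $\theta$, and it has two components. The Poisson bracket of the real and imaginary parts of the symbol is nonzero there, with opposite signs on the two. By the microlocal subelliptic theorem \cite[Ch.\ XXVII]{Hor}, $\db$ gains half a derivative on one component $\Sigma^-$, and $\db^*$ gains half a derivative on the other component $\Sigma^+$. The scalar theorem applies because in a local frame these operators are scalar up to terms of order zero, which are handled by iteration. In particular $v\in H^m$ microlocally away from $\Sigma^+$.

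Suppose $v\in H^t$, where $0\leq t\leq m-1/4$. Then $\alpha\in H^{t+1/2}$ microlocally away from $\Sigma^-$. Choose a scalar symbol of order $t+1/4$, elliptic on $\Sigma^+$ and supported in a closed cone disjoint from $\Sigma^-$. Cutting it off at frequency $1/\epsilon$ gives smoothing operators $P_\epsilon$ on $E$ and on $\Lambda^{0,1}\otimes E$. These operators, and their commutators with $\db$ and $\db^*$, are uniformly of order $t+1/4$. We have
$$
\|P_\epsilon v\|^2=\langle P_\epsilon v,[P_\epsilon,\db^*]\alpha\rangle+\langle[\db,P_\epsilon]v+P_\epsilon w,P_\epsilon\alpha\rangle\ .
$$
In both pairings the first entry is bounded in $H^{-1/4}$ and the second in $H^{1/4}$. Letting $\epsilon\to0$ shows that $v\in H^{t+1/4}$. The lemma follows by induction, starting from $t=0$.
\end{proof}

\begin{prop}\label{prop:sections}
If $\db$ has closed range, then $E$ and $E^*$ are generated by finitely many smooth CR sections.
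\end{prop}

\begin{proof}
Let $x\in M$ and $e\in E_x$. Since $\bar Z\neq0$, the equation $\db u=0$ has a formal power series solution at $x$ with $u(x)=e$. By Borel's lemma there is a smooth section $u$, supported near $x$, such that $u(x)=e$ and $\db u$ vanishes to infinite order at $x$. The Levi polynomial provides a holomorphic function $f$ near $x$ with $f(x)=0$ and $\re f\geq c\,\mathrm{dist}(x,\cdot)^2$ on $M$, where $c>0$. Then
$\db(e^{-kf}u)=e^{-kf}\db u\to0$ in $C^\infty$ as $k\to\infty$.
By Lemma \ref{lem:kohn}, this form equals $\db v_k$ with $v_k\to0$ in $C^\infty$. The CR sections $e^{-kf}u-v_k$ have values at $x$ tending to $e$. So CR sections span $E_x$, and by compactness finitely many of them generate $E$.

The canonical bundle $K$ of $X^{reg}$ restricts on $M$ to the line of two-forms spanned by $\theta\wedge\zeta$. Under the isomorphism $\Lambda^{0,1}\otimes K\simeq\Lambda^3$, the operator $\db$ of $E^*\otimes K$ is $d_A$. By Stokes' theorem this is, up to sign, the transpose of the operator $\db$ of $E$. It therefore has closed range, and so $E^*\otimes K$ is generated by CR sections. The same holds for $K^{-1}$ by Cartan's Theorem A on $X$, and hence for $E^*$.
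\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}\label{sec:proofA}
If $E$ bounds $\E$ on $\Omega$, then the double dual of the pullback of $\E$ to the smooth surface $\widehat\Omega$ is locally free. So (I) implies (II) by Theorem \ref{thm:don}. Adding a trivial summand and applying Corollary \ref{cor:BG}, we see that (II) implies (III). Proposition \ref{prop:unbounded} shows that (III) implies (IV).

Assume (IV). Let $\sigma_1,\dots,\sigma_a$ and $\tau_1,\dots,\tau_b$ be CR sections generating $E$ and $E^*$. The matrix of CR functions $\Phi=(\tau_k(\sigma_l))$ is the composition of a surjection and an injection of CR bundles,
\begin{equation}\label{eqn:matrix}
\OO^{\oplus a}\longrightarrow E\longrightarrow\OO^{\oplus b}\ .
\end{equation}
Smooth CR functions on $M$ extend holomorphically to $\widehat\Omega$, smoothly up to the boundary \cite{KR}. By normality they descend to $\Omega$. Extend $\Phi$ in this way, and let $r$ be the rank of $E$. The minors of size $r+1$ vanish on $M$, hence everywhere. Thus $\Phi$ has constant rank $r$ near $M$, and $E$ bounds the reflexive sheaf $(\im\Phi)^{**}$. This proves (I). \qed

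\section{Degenerations and neighborhoods of ample curves}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
Let $A_j\to A$ be the restricted Chern connections, and let $C_1=\sup_j\int_{Z_j}\kappa(H_j)$. Fix a metric $k$ on $E\oplus\OO$. Let $A_{k,j}$ be its Tanaka connection for the CR structure induced by $\E_j\oplus\OO$. By Corollary \ref{cor:BG},
$$
\CS(A_{k,j},A_j\oplus d)\geq-C_1\ .
$$
The formula in the proof of Lemma \ref{lem:tanaka} shows that $A_{k,j}\to A_k$ smoothly. Hence $\CS(A_k,A\oplus d)\geq-C_1$. Since $k$ was arbitrary, Theorem \ref{thm:A} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:alg}]
Necessity is contained in Theorem \ref{thm:A}. For the converse, take $\sigma_l$, $\tau_k$ and $\Phi$ as in Section \ref{sec:proofA}, with $E=\F|_M$. CR functions extend locally to the pseudoconvex side of $M$ \cite{Lewy}. So $\sigma_l$ and $\tau_k$ extend to holomorphic sections of $\F$ and $\F^*$ on a collar of $M$ inside $\Omega$, and they generate these bundles if the collar is thin. Their pairings agree with $\Phi$, since the boundary values do. Hence $\F\simeq\im\Phi$ on the collar. Gluing $\F$ to $(\im\Phi)^{**}$ gives a reflexive coherent sheaf on $Y$, which is algebraic by GAGA.
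\end{proof}

\section{The Donaldson functional on degenerating curves}

\subsection{Bott-Chern formulas}
Write $\Theta_h=\frac i{2\pi}F_h$ and $dd^c=\frac i{2\pi}\partial\bar\partial$. Let $h_0,h_1$ be metrics on a holomorphic bundle over a Riemann surface which agree outside a compact set. Donaldson's functional is
\begin{equation}\label{eqn:D}
\D(h_1,h_0)=\int_0^1d\tau\int\Tr\bigl(h_\tau^{-1}\dot h_\tau\,\Theta_{h_\tau}\bigr)\ ,
\end{equation}
where $h_\tau$ is a path of metrics that is constant outside a compact set. We recall its standard properties (see \cite{Don85,Don87} and \cite[Ch.\ VI]{Kob}).
\begin{itemize}
\item[(D1)] It does not depend on the path, so $\D(h_2,h_0)=\D(h_2,h_1)+\D(h_1,h_0)$.
\item[(D2)] $\D(he^u,h)=\int\Tr(u\,\Theta_h)+\int\langle\Psi(u)\bar\partial u,\bar\partial u\rangle$, where $\Psi(u)$ is positive definite and depends continuously on the pointwise value of $u$. In particular $\D(\cdot,h)\geq0$ if $h$ is flat.
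\item[(D3)] Given a holomorphic subbundle, $\D(h_1,h_0)$ is the sum of the functionals of the subbundle and of the quotient, plus a positive multiple of $\|\beta_1\|^2-\|\beta_0\|^2$. Here $\beta_i$ is the second fundamental form for $h_i$.
\item[(D4)] Let $\pi$ be a holomorphic submersion with one-dimensional fibres, and suppose $h_0=h_1$ outside a set which is proper over the base. Then the fibrewise functional satisfies $dd^c\D(h_1,h_0)=\pi_*\bigl(\kappa(h_1)-\kappa(h_0)\bigr)$.
\end{itemize}
Properties (D1) and (D2) also hold on a closed disc, for metrics with the same boundary values.

\begin{lem}\label{lem:P1}
Let $k_0$ be the standard metric on $\OO^{\oplus N}\to\PP^1$. Let $k$ be a metric equal to $g^*g$ on the disc $\{|w|\leq1\}$, where $g$ is a holomorphic matrix with $g(0)=1$. Then
$$
L:=\sup_{|w|\leq1/2}\log\|g(w)\|\leq C_N\bigl(1+\D(k,k_0)\bigr)\ .
$$
\end{lem}

\begin{proof}
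Write $\D=\D(k,k_0)$. For a standard basis vector $v$, let $\varphi_v=\log k(v,v)$. Apply (D3) to the line spanned by $v$, and (D2) to this line and to the quotient. This gives $\int|\nabla\varphi_v|^2\leq C\D$.

Let $m_v(\rho)$ be the mean of $\varphi_v$ on $\{|w|=\rho\}$. On the unit disc $\varphi_v=\log|gv|^2$ is subharmonic. The Poisson formula and the trace Poincar\'e inequality give $\varphi_v\leq m_v(1)+C\sqrt\D$ for $|w|\leq1/2$. Hence
$$
2L\leq\log N+\max_vm_v(1)+C\sqrt\D\ .
$$
Note that $L\geq0$, and put $\rho=e^{-L}/4$. By the Schwarz lemma, $\|g(w)-1\|\leq1$ for $|w|\leq\rho$, so $m_v(\rho)\leq\log4$. By Cauchy-Schwarz,
$m_v(1)-m_v(\rho)\leq C\sqrt{\D\log(1/\rho)}$.
Altogether $L\leq C\bigl(1+\sqrt{\D(L+2)}\bigr)$, which implies the lemma.
\end{proof}

\subsection{Branched covers}\label{sec:cover}
Let $\Delta=\{|z|<4\}$, and let $p$ be a finite branched cover of $\Delta$ which is unbranched outside a finite set $B\subset\{|z|<1\}$. Let $(E,h)$ be a Hermitian holomorphic bundle on the cover, and assume that $\det h$ is flat. Away from $B$, the bundle $W=p_*E$ has the metric $p_*h$ obtained by summing over the sheets.

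Fix a holomorphic frame of $W$ over $\{1<|z|<4\}$, which we call the \emph{outer frame}. Use it to extend $W$ to a bundle over $\PP^1$, still denoted by $W$. Fix also a metric $k_\infty$ over $\{1<|z|\leq\infty\}$ which equals $p_*h$ for $|z|\leq5/2$ and makes the outer frame orthonormal for $|z|\geq3$.

The metric $p_*h$ degenerates over $B$, and we regularize it as follows. Call $\epsilon>0$ \emph{small} if the closed discs of radius $3\epsilon$ about the points of $B$ are disjoint and lie in $\{|z|<2\}$. For such $\epsilon$, call a metric $h'$ on $E$ \emph{$\epsilon$-flat} if it equals $h$ over $\{|z|\geq2\}$ and is flat over the discs of radius $2\epsilon$. Near a point $x$ over $b\in B$, choose a coordinate $t$ with $t^e=z-b$, and an $h'$-orthonormal holomorphic frame $v_l$. The sections $t^av_l$, $0\leq a<e$, form a holomorphic frame of the summand of $W$ coming from $x$. They are orthogonal for $p_*h'$, with squared norms $e|z-b|^{2a/e}$.

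Fix once and for all a smooth positive radial function $\lambda$ on $\C$ with $\lambda(z)=|z|^2$ for $|z|\geq1$, and let $\lambda_\epsilon(z)=\epsilon^2\lambda(z/\epsilon)$. Replace the squared norms above by $e\,\lambda_\epsilon(z-b)^{a/e}$, and use $k_\infty$ for $|z|\geq2$. This turns $p_*h'$ into a smooth metric $[h']_\epsilon$ on $W\to\PP^1$. It does not depend on the choice of $t$ or $v_l$.

\begin{lem}\label{lem:push}
There is a constant $c$, depending only on the rank and the ramification indices, with the following property. If $h'$ is $\epsilon$-flat, $h''$ is $\delta$-flat, and $\det h'=\det h''$, then
$$
\D([h']_\epsilon,[h'']_\delta)=\D(h',h'')+c\log(\delta/\epsilon)\ .
$$
\end{lem}

\begin{proof}
First let $h'=h''$, and use the path $[h']_\eta$ with parameter $\log\eta$. The inner integral in \eqref{eqn:D} is a sum of terms
$$
-\frac{a^2}{e^2}\int_\C\frac{\partial\log\lambda_\eta}{\partial\log\eta}\,dd^c\log\lambda_\eta\ .
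$$
These do not depend on $\eta$, by scaling. This proves the special case and defines $c$. By (D1), it remains to treat the case where $\epsilon=\delta$ is as small as we like.

In a holomorphic frame near each $x\in p^{-1}(B)$, write $h''=G_0^*G_0$ and $h'=G_1^*G_1$ with $G_0,G_1$ holomorphic. Join $G_0$ to $G_1$ through invertible holomorphic matrices $G_\tau$. Patching $G_\tau^*G_\tau$ with $(1-\tau)h''+\tau h'$ gives a path $h_\tau$ of $\epsilon$-flat metrics from $h''$ to $h'$. Outside the discs of radius $\epsilon$, the paths $h_\tau$ and $[h_\tau]_\epsilon$ contribute equally to \eqref{eqn:D}. Over these discs $h_\tau$ contributes nothing.

On the summand of $W$ coming from $x$ we have $[h_\tau]_\epsilon=(p_*G_\tau)^*\,k\,(p_*G_\tau)$, where $k$ is block diagonal with scalar blocks $e\lambda_\epsilon(z-b)^{a/e}$. So the contribution of this summand at time $\tau$ is
$$
2\re\int\Tr\bigl(p_*(\dot G_\tau G_\tau^{-1})\,\Theta_k\bigr)\ .
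$$
Each diagonal block of $p_*(\dot G_\tau G_\tau^{-1})$ is holomorphic in $z$, with value $\dot G_\tau G_\tau^{-1}(x)$ at $b$. The form $dd^c\log\lambda_\epsilon$ is radial with integral one. By the mean value property, the contribution equals
$$
-\frac{e-1}2\,\frac d{d\tau}\log\det h_\tau(x)\ .
$$
Its integral over $\tau$ vanishes because $\det h'=\det h''$.
\end{proof}

Suppose now that $W\to\PP^1$ is trivial. Let $\sigma_1,\dots,\sigma_N$ be the global frame which agrees with the outer frame at $\infty$, and let $k_0$ be the flat metric for which it is orthonormal. Let $g(z)$, $|z|>1$, be the matrix of the $\sigma_l$ in the outer frame, and put $L=\sup_{|z|\geq6}\log\|g(z)\|\geq0$. We define the \emph{renormalized Donaldson functional} by
\begin{equation}\label{eqn:M}
\M=\D(h,h')+\D([h']_\epsilon,k_0)+c\log\epsilon\ ,
\end{equation}
where $h'$ is any $\epsilon$-flat metric with $\det h'=\det h$. By Lemma \ref{lem:push} and (D1), $\M$ depends neither on $h'$ nor on $\epsilon$.

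\begin{lem}\label{lem:lower}
For every small $\epsilon$, we have $\M\geq C_N^{-1}L-2+c\log\epsilon$.
\end{lem}

\begin{proof}
Consider one of the closed discs lying over $\{|z-b|\leq3\epsilon\}$. By Theorem \ref{thm:don} we may write $h=h_\flat e^u$ on it, with $h_\flat$ flat and $u=0$ on the boundary. Since $\det h$ is flat, $\Tr u$ is harmonic, and hence zero. Let $\chi$ be a cut-off function which equals one near the boundary, is supported in a collar of width $\eta$, and satisfies $|d\chi|\leq C/\eta$. Set $h'=h_\flat e^{\chi u}$ on each such disc, and $h'=h$ elsewhere. For $\eta$ close to zero, $h'$ is $\epsilon$-flat, and $\det h'=\det h$. On each disc,
$$
\D(h,h')=\D(h,h_\flat)-\D(h',h_\flat)\geq-\D(h',h_\flat)\ .
$$
The sections $\chi u$ are bounded in $C^1$ and are supported in a set of area $O(\eta)$. So the right hand side tends to zero with $\eta$, by (D2). We may thus arrange that $\D(h,h')\geq-1$.

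In the frame $\sigma_l$, the metric $[h']_\epsilon$ equals $g^*g$ for $|z|\geq3$. Lemma \ref{lem:P1} with $w=3/z$ gives $\D([h']_\epsilon,k_0)\geq C_N^{-1}L-1$.
\end{proof}

Note that this lower bound does not involve the curvature of $h$.

\subsection{Families over a punctured disc}\label{sec:family}
Let $D=\{|s|<1\}$ and $D^*=D\setminus\{0\}$. Let $P(s,z)$ be a monic polynomial in $z$ with holomorphic coefficients on $D$. Assume that its roots lie in $\{|z|<1\}$ and are distinct for $s\neq0$. Let
$$
p:Y\longrightarrow(D^*\times\Delta)\cup(D\times\{1<|z|<4\})
$$
be a finite cover by a smooth complex surface, unbranched outside $\{P=0\}$. Near a point over a root $b(s)$, there are coordinates in which $p(s,t)=(s,b(s)+t^e)$. In particular the constant $c$ is the same for all $s\neq0$.

Let $(E,h)$ be a Hermitian holomorphic bundle on $Y$ with $\det h$ flat. Suppose we are given a holomorphic outer frame of $W=p_*E$ over $D\times\{1<|z|<4\}$, and choose $k_\infty$ smooth over $D\times\{1<|z|\leq\infty\}$. Assume that $W$ is trivial on $\{s\}\times\PP^1$ for some $s\neq0$. Then $W$ has degree zero on each fibre over $D^*$, and it is nontrivial exactly on the fibres where $H^0(W(-1))\neq0$. These lie over a discrete set $J\subset D^*$.

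The direct image of $W$ on $D^*$ is coherent by Grauert's theorem. Evaluation at $\infty$ maps it to $\OO^{\oplus N}$, and this map is an isomorphism outside $J$. So the $\sigma_l$ and $g$ are meromorphic over $D^*$, with poles only over $J$.

\begin{prop}\label{prop:growth}
If the positive part of $\kappa(h)$ has finite integral over $Y$, then there is $m$ such that $\|g(s,z)\|\leq|s|^{-m}$ for all $|z|\geq6$ and all $s\neq0$ sufficiently close to $0$.
\end{prop}

\begin{proof}
The functions $\M(s)$ and $L(s)$ are defined on $D^*\setminus J$. We first compute $dd^c\M$ near a point $s_0$ of this set. Over a neighborhood of $s_0$, choose a metric $h'$ with $\det h'=\det h$ which equals $h$ for $|z|\geq2$ and has an orthonormal holomorphic frame near each component of $p^{-1}\{P=0\}$. This is possible because $\det h$ is flat. Shrinking the neighborhood, we may assume that $h'$ is $\epsilon$-flat on all fibres for one $\epsilon$. The metrics $[h']_\epsilon$ then form a smooth metric on the total space.

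Over the discs of radius $2\epsilon$, this metric is diagonal in a holomorphic frame, and its entries depend only on the holomorphic function $z-b(s)$. So $\kappa([h']_\epsilon)=0$ there. It follows that $\kappa([h']_\epsilon)=p_*\kappa(h')$ on all of $\{|z|\leq2\}$. Also $\kappa(k_0)=0$. Applying (D4) to \eqref{eqn:M}, we see that the terms involving $h'$ cancel, and
\begin{equation}\label{eqn:ddcM}
dd^c\M=\mu:=\int_{p^{-1}\{|z|\leq2\}}\kappa(h)+\int_{|z|\geq2}\kappa(k_\infty)\ .
\end{equation}
Here both integrals are taken along the fibres. The form $\mu$ is smooth on $D^*$, and its second term is smooth on $D$. By hypothesis, the positive part $\mu^+$ therefore has finite mass on $D'=\{|s|<1/2\}$. Its potential
$$
\psi(s)=\int_{D'}\log|s-s'|^2\,\mu^+(s')
$$
satisfies $\psi\leq0$ and $dd^c\psi=\mu^+$ on $D'$.

The discriminant of $P$ vanishes to finite order at $0$. So there are $c_1,q>0$ such that $\epsilon=c_1|s|^q$ is small for the fibre over each $s\in D'\setminus\{0\}$. By Lemma \ref{lem:lower}, for a large constant $C_2$ we have
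$$
\phi:=\M-\psi+C_2\log\frac1{|s|}\ \geq\ C_N^{-1}L\ \geq\ 0
$$
on $D'\setminus(J\cup\{0\})$. By \eqref{eqn:ddcM}, $\phi$ is superharmonic there. Since it is bounded below and $J\cup\{0\}$ is closed and countable, $\phi$ extends to a superharmonic function on $D'$.

If $g$ has a pole over $s_1\in J\cap D'$, then $L\geq\log(1/|s-s_1|)-C$ near $s_1$. The Riesz measure of $\phi$ then has an atom at $s_1$, whose mass is bounded below in terms of $N$ alone. This measure is locally finite, so $g$ has no poles over some punctured disc about $0$. On that punctured disc $L$ is subharmonic and nonnegative. The mean of the superharmonic function $\phi$ on $\{|s|=\rho\}$ is $O(\log1/\rho)$, and so the same is true of $L$. The sub-mean value inequality on the disc of radius $|s|/2$ about $s$ now gives $L(s)=O(\log1/|s|)$.
\end{proof}

\section{The extension theorem}
We will use the following form of Levi's theorem \cite[Ch.\ 1]{Siu74}. Let $G$ be a connected complex manifold and let $f$ be meromorphic on $G\times D^*$. If $f(w,\cdot)$ is defined and extends meromorphically to $D$ for all $w$ in a set of positive measure, then $f$ extends meromorphically to $G\times D$.

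\subsection{Construction of sections}
Let $x\in S$, and assume \eqref{eqn:mass} near $x$. Since $\kappa(h\oplus h^*)=2\kappa(h)$, the bundle $E\oplus E^*$ also satisfies \eqref{eqn:mass}, and its determinant is flat. After shrinking $V$, there is a finite surjective map $p$ from $V$ to a neighborhood of $p(x)=0$ in $\C^n$. Let $H$ be a hypersurface containing $p(S)$ and the branch locus. The sheaf $W=p_*(E\oplus E^*)$ is locally free outside $p(S)$.

\begin{prop}\label{prop:generate}
Let $\ell\subset\C^n$ be a line through $0$ whose germ is not contained in $H$. Near $0$, there are finitely many sections of $W$, defined outside $p(S)$, which generate $W$ outside a hypersurface invariant under translation along $\ell$.
\end{prop}

\begin{proof}
Choose linear coordinates $(y,z)\in\C^{n-1}\times\C$ in which $\ell$ is the $z$-axis. After rescaling $z$, there is a polydisc $U$ such that $H\cap(U\times\Delta)$ is the zero set of a Weierstrass polynomial $P(y,z)$ without multiple factors, whose roots lie in $\{|z|<1\}$. The projection of $p(S)$ to $U$ is analytic of dimension at most $n-2$. Shrinking $U$, choose a hypersurface $\Sigma\subset U$ containing this projection and the zeros of the discriminant of $P$.

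The manifold $U\times\{1<|z|<4\}$ is Stein and has the homotopy type of a circle. By the Oka-Grauert principle, $W$ has a holomorphic frame over it. Fix $y_0\in U\setminus\Sigma$. After multiplying the frame by a matrix depending only on $z$, we may assume that it extends to a frame over $\{y_0\}\times\Delta$. Taking it as the outer frame, we obtain a bundle $W$ over
$$
U'=\bigl((U\setminus\Sigma)\times\PP^1\bigr)\cup(U\times\Delta_\infty)\ ,\qquad\Delta_\infty=\{1<|z|\leq\infty\}\ ,
$$
which is trivial on $\{y_0\}\times\PP^1$. As in Section \ref{sec:family}, it is trivial on the fibres outside a proper analytic subset $J\subset U\setminus\Sigma$. The sections $\sigma_l$ and the matrix $g$ are meromorphic over $U\setminus\Sigma$, with poles only over $J$.

Near a smooth point of $\Sigma$, choose coordinates $y=(y',s)$, $s\in D$, in which $\Sigma=\{s=0\}$. For almost every $y'$, the punctured disc $\{y'\}\times D^*$ is not contained in $J$. Furthermore
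$\omega^2\wedge p^*\dVol_{y'}\leq C\omega^n$. So \eqref{eqn:mass} and Fubini's theorem show that $\kappa^+(h)\omega^2$ is integrable on the surface lying over almost every such disc. By Proposition \ref{prop:growth}, $g(y',s,z)$ is meromorphic at $s=0$ for almost every $y'$ and all $|z|\geq6$. Levi's theorem extends $g$ meromorphically across the smooth part of $\Sigma\times\Delta_\infty$. What remains has codimension at least two, so $g$ is meromorphic on $U\times\Delta_\infty$.

The polar divisor of $g$ projects into $\Sigma\cup J$, which has empty interior in $U$. It is therefore pulled back from $U$. Choose a nonzero holomorphic function $f$ on $U$ which vanishes on $\Sigma$ and makes $fg$ holomorphic. Each possible polar component of $f\sigma_l$ is a union of fibres, so it meets $U\times\Delta_\infty$. Hence the $f\sigma_l$ are holomorphic on $U'$. If $f(y)\neq0$, they form a basis at $(y,\infty)$. They then form a frame along $\{y\}\times\PP^1$, because $\det W$ has degree zero there.

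It remains to extend these sections across $(\Sigma\times\Delta)\setminus p(S)$. Near a smooth point of this hypersurface, expand a section in a Laurent series in a local frame of $W$. If the negative coefficients vanish on an open set, then they vanish identically. So the set of smooth points at which the section extends is open and closed. Every connected component of the smooth locus meets $\{|z|>1\}$, where the section is already defined. Hence it extends across all smooth points, and then across the singular ones by Hartogs' theorem. The extended sections generate $W$ outside $\{f=0\}\times\Delta$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}
A reflexive extension of $E$ must be its direct image under the inclusion $X\setminus S\hookrightarrow X$. So the question is local near a point $x\in S$.

Assume \eqref{eqn:mass}. Apply Proposition \ref{prop:generate} to one line, obtaining a hypersurface $H_1$. Apply it again to a general second line, obtaining $H_2$. No component of the germ of $H_1$ is invariant along a general line, so $H_1\cap H_2$ has codimension at least two near $0$. Let $S'=p^{-1}\bigl((H_1\cap H_2)\cup p(S)\bigr)$.

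Sections which generate $W$ at a point also generate $E\oplus E^*$ at all points above it. Hence $E$ and $E^*$ are generated by finitely many sections on the complement of $S'$ in a neighborhood of $x$. Form the matrix $\Phi$ of their pairings, as in \eqref{eqn:matrix}. By normality it extends holomorphically across $S'$. The coherent sheaf $(\im\Phi)^{**}$ is isomorphic to $E$ outside $S'$. Both are reflexive on $X\setminus S$, so they are isomorphic outside $S$.

Conversely, suppose $E$ extends to a coherent sheaf $\E$. Choose a surjection $\OO^{\oplus a}\to\E$ near $x$, and let $h$ be the quotient metric. It is pulled back by a meromorphic map $\gamma$ to a Grassmannian, with K\"ahler form $\omega_G$. On complex $2$-planes $\kappa(h)\leq C\gamma^*\omega_G^2$, and therefore
$$
\kappa^+(h)\,\omega^n\leq C\,\gamma^*\omega_G^2\wedge\omega^{n-2}\ .
$$
The right hand side is integrable near $x$, since the closure of the graph of $\gamma$ is an analytic set and so has locally finite volume. \qed

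\begin{proof}[Proof of Corollary \ref{cor:B}]
In case (1), $\kappa^+(h)=0$. In case (2), consider a point where $\kappa^+(h)>0$, and choose a $2$-plane on which this value is attained. Let $\alpha$ be a decomposable $(n-2,0)$-form whose kernel is this plane, with $|\alpha|_\omega=1$. Then
$$
\kappa^+(h)\,\omega^n\leq C\,|\kappa(h)\wedge\alpha\wedge\bar\alpha|\leq C\,|F_h|_g^2\,|\alpha|_g^2\dVol_g\ ,
$$
with constants depending only on $n$. We have $|\alpha|_g\leq1$ both when $n=2$ and when $g\geq\omega$. So \eqref{eqn:mass} holds, and Theorem \ref{thm:B} applies.
\end{proof}

\end{document}
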